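\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathcal T}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\ZZ{\mathcal Z}
\newcommand\rr{\mathfrak r}
\newcommand\am{\mathfrak a_M}
\newcommand\tp{\mathrm{temp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
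\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Construction and rationality of relative discrete series]{Construction and rationality of the relative discrete series of reductive $p$-adic homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 22E35}
\keywords{$p$-adic symmetric space, relative discrete series, Bernstein centre, Galois conjugation}

\begin{abstract}
Let $H$ be a reductive subgroup of a reductive $p$-adic group $G$. We give a single construction of all the relative discrete series of $H\backslash G$. It applies to every symmetric space, tempered or not, in every residual characteristic. The cuspidal supports are vertices of an explicit toric arrangement, and the spectral projections are stationary limits of explicit elements of the Bernstein centre. We deduce that the exponents are roots of unity times rational powers of $p$, with bounded denominators, and that the discrete spectrum of $H\backslash G$ is defined over $\Q$. In particular, every automorphism of $\C$ permutes the relative discrete series and preserves their multiplicities.
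\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ and let $G$ be the group of $F$-points of a connected reductive $F$-group. Let $H$ be an open subgroup of finite index in the $F$-points of a reductive subgroup, and put $X=H\backslash G$. We call the irreducible subrepresentations of $L^2(X)$ the relative discrete series (RDS) of $X$. The main example is a symmetric space, where $H=Z_GG^\theta$ for an involution $\theta$ and $Z_G$ is the centre of $G$. This paper gives one construction that produces all RDS of all such spaces. We use it to show that square integrability on $X$ does not depend on the topology of $\C$.

Sakellaridis--Venkatesh \cite{SV}, for a class of spherical varieties, and Delorme \cite{Del18}, for symmetric spaces, reduce the Plancherel formula to the RDS of $X$ and of smaller spaces. These results do not determine the RDS. Smith \cite{Smi} constructed families of RDS for $\GL_n(F)\times\GL_n(F)\backslash\GL_{2n}(F)$ and $\GL_n(F)\backslash\GL_n(E)$ by induction from $\theta$-stable parabolic subgroups, using the criterion of Kato--Takano \cite{KT}. He left open both exhaustion and the extension to other spaces. Complete Plancherel formulas were later found for these two spaces \cite{BP,Duh} and for $\Sp_{2n}\backslash\GL_{2n}$ \cite{LO}, by methods special to each case. In general, the conjectures of \cite[\S16]{SV} attach RDS to discrete parameters of a dual group. One therefore expects the exponents of RDS to be powers of $p$, up to roots of unity, and the set of RDS to be stable under $\Aut(\C)$. We prove both statements without reference to parameters.

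To state the result, fix a Bernstein component, given by a cuspidal representation $\sigma$ of a Levi subgroup $M$. The unramified twists $\sigma\chi$ are parametrized by a complex torus $\T$, and the corresponding factor of the Bernstein centre is $\C[\T]^W$ for a finite group $W$. We consider two finite families of hypersurfaces in $\T$. The first consists of the poles of Harish-Chandra's rank one $\mu$-functions. The second is attached to finitely many cocharacters $\beta$ of $H$. If $Q$ is the parabolic subgroup of $G$ defined by $\beta$ and $b=\beta(\varpi)$, with $\varpi$ a uniformizer, then the equations are
\[
\omega_{\sigma\chi}(b')=\delta_{Q\cap H}(b)\,\delta_Q(b)^{-1/2}.
\]
Here $\omega$ denotes the central character and $b'$ runs over the conjugates of $b$ in the split centre $A_M$ of $M$. For a symmetric space, the groups $Q$ are $\theta$-stable. A \emph{vertex} is an isolated point of an intersection of these hypersurfaces. To a vertex $s$, with stabilizer $W_s$, we attach the central elements
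\[
E_n(\chi)=\frac1{|W_s|}\sum_{w\in W}g(w\chi)\left(\frac{(w\chi)(a)}{s(a)}\right)^n,\qquad n\geq0.
\]
The polynomial $g$ separates $s$ from the other vertices, and $a$ is a generic character of $\T$ whose direction is close to that of $\log|s|$ (see Definition \ref{adapted}).

\begin{thm*}[Theorem \ref{main}]
Let $X=H\backslash G$ be as above.
\begin{enumerate}
\item The cuspidal support of every RDS is a vertex.
\item For $\varphi\in C_c^\infty(X)$ and $x\in X$, the sequence $(E_n\varphi)(x)$ is eventually constant. The limit function is the orthogonal projection of $\varphi$ onto the sum of the RDS with cuspidal support $(M,\sigma s)$.
\item There is an integer $N\geq1$, depending only on $G$ and $H$, such that the cuspidal support $(M,\rho)$ of any RDS satisfies $\omega_\rho(a)^N\in p^{\Z}$ for all $a\in A_M$.
\item For every $\gamma\in\Aut(\C)$ and every irreducible $\pi$, the representations $\pi$ and $\pi^\gamma$ have the same multiplicity in $L^2(X)$. The projection onto the discrete spectrum of any $\Q$-valued $\varphi\in C_c^\infty(X)$ is $\Q$-valued.
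\end{enumerate}
\end{thm*}

For symmetric spaces, it follows that an invariant linear form is square integrable if and only if its Galois conjugates are. It also follows that the inequalities in the Kato--Takano criterion hold with a gap that is uniform over all RDS (Corollary \ref{symm}).

\begin{rmk}
Part (4) is not a formal consequence of the rationality of Hecke operators. For instance, the self-adjoint operator $(Af)_n=f_{n-1}+f_{n+1}+\delta_{n,2}f_n$ on $\ell^2(\{1,2,\dots\})$ has the eigenvalue $y+y^{-1}$, where $y$ is the real root of $y^3+y=1$. Two conjugates of this eigenvalue are not real.
\end{rmk}

There are two close precedents. The Galois stability of the discrete series of $G$ itself is due to Clozel (unpublished) and Kazhdan--Solleveld--Varshavsky \cite{KSV}. Their argument compares formal degrees with multiplicities in $L^2(\Gamma\backslash G)$, and says nothing about representations of Plancherel measure zero for $G$, such as those of \cite{Smi}. Part (3) is a $p$-adic counterpart of the theorem of Kr\"otz--Kuit--Opdam--Schlichtkrull \cite{KKOS} that the discrete series of a real spherical space have real infinitesimal characters lying in a lattice. In the $p$-adic case, finiteness of the discrete spectrum at each fixed level was known for wavefront and symmetric spaces \cite{SV,Del18}.

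Our proof shows that the moments of a spectral measure on $X$ satisfy difference equations of the kind introduced by De Concini--Procesi--Vergne \cite{DPV} for partition functions. Positivity then allows us to read the atoms of the measure from its moments. The geometry of centres and tempered forms is borrowed from the residue calculus of Langlands, Heckman--Opdam \cite{HO} and Heiermann \cite{Hei}. We do not obtain a closed list of the vertices that carry RDS, nor the optimal $N$ (see Remark \ref{limits}).

Section \ref{sec-not} fixes notation. The arrangement is defined in Section \ref{sec-arr}, and Section \ref{sec-spec} collects the harmonic analysis that we use. The main theorem is proved in Section \ref{sec-main} from two results whose proofs come afterwards. These are Proposition \ref{red} on reducibility points, in Section \ref{sec-red}, and Proposition \ref{atom} on atoms, in Section \ref{sec-mom}.

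\section{Notation and conventions}\label{sec-not}

Let $q$ be the order of the residue field of $F$. Let $G=\mathbf G(F)$, let $\mathbf H\subset\mathbf G$ be a reductive $F$-subgroup, not necessarily connected, and let $H$ be open of finite index in $\mathbf H(F)$. By shrinking $H$, one includes in this setting the twists of $L^2(X)$ by characters of finite order. We normalize the measures on $G$, $H$ and $X$ so that compact open sets have rational volume. For an irreducible smooth representation $\pi$, let $\pr_\pi$ be the orthogonal projection of $L^2(X)$ onto its $\pi$-isotypic subspace.

Fix a maximal split torus $A_H$ of $\mathbf H^\circ$ and a maximal split torus $A_0\supset A_H$ of $\mathbf G$, with Weyl group $W_0$. Fix a $W_0$-invariant inner product on $X_*(A_0)\otimes\R$. All Levi subgroups of $G$ contain $A_0$. Parabolic induction $\iota_P^G$ and Jacquet modules $\pi_U$ are normalized.

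A compact open subgroup $K$ is \emph{good} if it has an Iwahori factorization with respect to each parabolic subgroup containing $A_0$. There are arbitrarily small good subgroups. We write $e_K$ for the idempotent of $K$, and $T_b=e_K*\delta_b*e_K$ for $b\in A_0$.

\subsection{Bernstein components}
Each Bernstein component has a representative $(M,\sigma)$ for which $\omega_\sigma$ has finite order. We always choose such a representative, so $\sigma$ is unitary. Let $\T$ be the torus of unramified characters of $M$ modulo the finite stabilizer of $\sigma$. Its character lattice $\Lambda$ has finite index in $M/M^1$, where $M^1$ is generated by the compact subgroups, and contains the image of $A_M$. We identify $\Lambda\otimes\R$ with $\am=X_*(A_M)\otimes\R$ by $\beta(\varpi)\mapsto\beta$. For $a\in\Lambda$ and $\chi\in\T$, put
\[
x_a(\chi)=\chi(a),\qquad \re\chi=\log|\chi|\in\am^*,\qquad\chi^*=\bar\chi^{-1}.
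\]

Let $W$ be the stabilizer in $N_G(M)/M$ of the set of twists of $\sigma$. It acts on $\T$ by automorphisms composed with unitary translations. The action commutes with $*$, and $\re$ is equivariant for an orthogonal action on $\am^*$. For $g\in\C[\T]$ we write $g^\natural$ for its average over $W$, and $g^*(\chi)=\overline{g(\chi^*)}$.

The algebra $\ZZ=\C[\T]^W$ is a direct factor of the Bernstein centre \cite{BD}. It acts on every smooth representation, and $z$ acts on $\iota_P^G(\sigma\chi)$ by $z(\chi)$. Its action on $C_c^\infty(G)$ commutes with left and right translations.

\subsection{Galois conjugation}\label{sec-gal}
For $\gamma\in\Aut(\C)$, let $\pi^\gamma=\C\otimes_{\gamma,\C}\pi$. By transport of structure, $\gamma$ also acts on the Bernstein centre, and
\begin{equation}\label{galz}
\gamma\circ(z\varphi)=z^\gamma(\gamma\circ\varphi),\qquad\varphi\in C_c^\infty(X).
\end{equation}
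Fix $P$ with Levi factor $M$, and let $\sigma'$ be the twist of $\sigma^\gamma$ by the quadratic character $(\gamma\circ\delta_P^{1/2})\delta_P^{-1/2}$. Then $\omega_{\sigma'}$ has finite order. A finite group of characters is stable under $\gamma$, so $\sigma$ and $\sigma'$ have the same torus $\T$. Writing $\gamma\chi=\gamma\circ\chi$, we have $\iota_P^G(\sigma\chi)^\gamma\cong\iota_P^G(\sigma'\cdot\gamma\chi)$. Thus $\chi\mapsto\gamma\chi$ carries the $W$-orbits for $\sigma$ to those for $\sigma'$, and $z^\gamma(\gamma\chi)=\gamma(z(\chi))$.

\section{Parabolic subgroups attached to $H$ and a toric arrangement}\label{sec-arr}

\subsection{Cocharacters of $H$}
For a cocharacter $\beta$, let $r_G(\beta)$ be the sum of the positive weights of $\beta$ on the Lie algebra of $G$, counted with multiplicity. Define $r_H(\beta)$ in the same way for $\beta\in X_*(A_H)$. Let $Q_\beta$ be the parabolic subgroup of $G$ on whose Lie algebra the weights are nonnegative. Then $\delta_{Q_\beta}(\beta(\varpi))=q^{-r_G(\beta)}$.

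Put $H_1=\mathbf H^\circ(F)$ and choose an open normal subgroup $H_2$ of finite index in $H_1$ that is contained in $H$. Choose a closed Weyl chamber of $H_1$ in $X_*(A_H)\otimes\R$. Subdivide it into a rational simplicial fan, each cone of which lies in a closed Weyl chamber of $G$. On each ray choose a nonzero cocharacter $\beta$ divisible by $[H_1:H_2]$, so that $\beta(F^\times)\subset H_2$. Let $\B$ be the finite set of these cocharacters. It is fixed once and for all.

\begin{lem}\label{haar}
Let $f\in C_c^\infty(G)$. There are finitely many tuples $(f';\beta_1,\dots,\beta_r)$, with $r\geq0$, such that for all $z$ in the Bernstein centre
\begin{equation}\label{haareq}
\int_H(zf)(h)\,dh=\sum_{(f';\beta_1,\dots,\beta_r)}\ \sum_{n\in\Z_{\geq0}^r}q^{\sum_jn_jr_H(\beta_j)}\,(zf')(b_1^{-n_1}\cdots b_r^{-n_r}).
\end{equation}
Here $f'\in C_c^\infty(G)$ and $b_j=\beta_j(\varpi)$. The $\beta_j\in\B$ are linearly independent and lie in one closed Weyl chamber of $G$. For each $z$, only finitely many terms are nonzero.
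\end{lem}

\begin{proof}
Since $z$ commutes with translations, we may replace $H$ by $H_2$. Write $H_1=\bigsqcup_mK_HmK_H$ for the Cartan decomposition relative to a special maximal compact subgroup. The element $m$ runs over the dominant points of a lattice in $X_*(A_H)\otimes\R$. Let $\delta$ be the modular character of the minimal parabolic subgroup of $H_1$. By the usual volume formula, $\vol(K_HmK_H)\delta(m)$ depends only on the face of the chamber containing $m$. (This follows from the Iwahori factorization of $K_H\cap mK_Hm^{-1}$ along the parabolic subgroup defined by $m$.)

The relative interior of a cone of the fan lies in one face. Its lattice points form a finite disjoint union of sets $\{m_0b_1^{n_1}\cdots b_r^{n_r}:n\in\Z_{\geq0}^r\}$. On such a set the volume is $c\,q^{\sum n_jr_H(\beta_j)}$ for a constant $c$. Since the $b_j$ lie in the normal subgroup $H_2$, the substitution $h\mapsto h^{-1}$ gives \eqref{haareq} with
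\[
f'(y)=c\iint_{K_H\times K_H}1_{H_2}(k_1m_0k_2)\,f(k_2^{-1}ym_0^{-1}k_1^{-1})\,dk_1\,dk_2 .
\]
The sums are finite because $zf'$ has compact support.
\end{proof}

\subsection{The arrangement}
Fix $(M,\sigma)$. For a reduced root $\alpha$ of $A_M$, let $M_\alpha\supset M$ be the associated Levi subgroup and let $\mu_\alpha$ be its $\mu$-function. Let $b_\alpha$ be the generator of $\Lambda\cap\R\alpha^\vee$ that is a positive multiple of $\alpha^\vee$. Then $\mu_\alpha(\sigma\chi)$ is a rational function of $y=\chi(b_\alpha)$. By results of Harish-Chandra and Silberger (see \cite[\S1]{Sol}), it is either constant or, after a unitary change of base point, a positive multiple of
\begin{equation}\label{mu}
\mu_0(y)=\frac{(1-y^2)(1-y^{-2})}{(1-uy)(1-uy^{-1})(1+vy)(1+vy^{-1})},\qquad0<u\leq v\leq1,\ u<1.
\end{equation}
In the second case, the new base point is fixed by the nontrivial element of $N_{M_\alpha}(M)/M$.

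\begin{defn}\label{arr}
The \emph{arrangement} $\A$ is the disjoint union of the following two finite sets of pairs $(b,c)\in(\Lambda\setminus\{0\})\times\C^\times$.
\begin{enumerate}
\item The \emph{reducibility pairs} are $(b_\alpha,c)$, where $c$ is a pole of $\mu_\alpha$ as a function of $\chi(b_\alpha)$.
\item The \emph{$H$-pairs} are $(b,\ \omega_\sigma(b)^{-1}q^{r_G(\beta)/2-r_H(\beta)})$, where $\beta\in\B$ and $b=\beta'(\varpi)$ for a $G$-conjugate $\beta'\in X_*(A_M)$ of $\beta$.
\end{enumerate}
\end{defn}

The pair $(b,c)$ defines the function $d_{b,c}=1-x_b/c$ and the hypersurface $d_{b,c}=0$. The group $W$ permutes the functions of each type.

\begin{rmk}
For a symmetric space, $Q_\beta$ is $\theta$-stable. An $H$-pair then records the condition on the central character under which integration over the closed orbit can define an invariant form on a representation induced from $Q_\beta$, as in \cite{Smi}. For Galois pairs, $r_G/2-r_H=0$. For $\GL_n\times\GL_n\subset\GL_{2n}$ and $\beta=(1^i,0^{n-i};1^j,0^{n-j})$, it equals $(i-j)^2/2$. For $\Sp_{2n}\subset\GL_{2n}$ and $\beta=(1^i,0^{2n-2i},(-1)^i)$, it equals $-i$, which accounts for the exponents $\pm1/2$ of Speh representations.
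\end{rmk}

A \emph{flat} is a subspace $\rr\subset\am$, possibly zero, spanned by some of the vectors $b$ occurring in $\A$. For a rational subspace $\rr$, let $\T_\rr$ be the subtorus of characters trivial on $\Lambda\cap\rr$, and let $\T_\rr^u$ be its maximal compact subgroup. For $\chi\in\T$, let $\rr(\chi)$ be the span of the $b$ for which $(b,\chi(b))\in\A$.

The cosets $L=\chi\T_{\rr(\chi)}$ are the \emph{layers}. They are connected components of intersections of the hypersurfaces, so there are finitely many. Write $\rr_L=\rr(\chi)$. The sets $L^\circ=\{\chi'\in L:\rr(\chi')=\rr_L\}$ partition $\T$. A \emph{vertex} is a layer of dimension zero. The \emph{centre} $c_L$ is the point of the affine space $\re L$ nearest to the origin. Put $L^{\tp}=\{\chi\in L:\re\chi=c_L\}$. This is a coset of $\T^u_{\rr_L}$, and we give such cosets the invariant probability measure $d\chi$.

Let $k=|W_0|(1+\dim A_H)$. For a flat $\rr$, define
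\[
D_\rr=\prod_{(b,c)\in\A,\ b\notin\rr}d_{b,c}^{\,k}.
\]
Then
\begin{equation}\label{Dzero}
D_\rr(\chi)\neq0\iff\rr(\chi)\subset\rr.
\end{equation}
Let $J\subset\C[\T]$ be the ideal generated by the $D_\rr$ with $\rr\neq\am$. By \eqref{Dzero}, its zeros are the vertices. Hence $d_J=\dim\C[\T]/J$ is finite, and $J$ contains every polynomial vanishing to order at least $d_J$ at all the vertices.

\begin{defn}\label{adapted}
Let $s\in\T$. A pair $(g,a)\in\C[\T]\times\Lambda$ is \emph{adapted to} $s$ if:
\begin{enumerate}
\item $g(s)=1$, and $g$ vanishes to order at least $d_J$ at each vertex other than $s$;
\item $a$ lies in no flat other than $\am$;
\item $\ip{\re s-c_L}{a}>0$ for each layer $L\ni s$ with $c_L\neq\re s$.
\end{enumerate}
Given such a pair, put $E_n=|Ws|\,\big(g\,x_a^n/s(a)^n\big)^\natural\in\ZZ$.
\end{defn}

Adapted pairs exist. Indeed, if $s\in L$, then $\re s-c_L$ is orthogonal to $c_L$, so its inner product with $\re s$ is $\|\re s-c_L\|^2$. Therefore (3) holds whenever the direction of $a$ is close enough to that of $\re s$. If $\re s=0$, then (3) is vacuous.

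\section{Spectral measures and the Plancherel formula for $G$}\label{sec-spec}

\subsection{Spectral measures}
Put $Y=\{\chi\in\T:\chi^*\in W\chi\}$. For $z\in\ZZ$ we have $z^*=\bar z$ on $Y$. For $s\in\T$, let $\pr_s$ be the sum of the $\pr_\pi$ over the finitely many $\pi$ with cuspidal support $(M,\sigma s)$.

\begin{lem}\label{meas}
Let $\varphi\in C_c^\infty(X)$.
\begin{enumerate}
\item There is a finite positive $W$-invariant measure $m_\varphi$, with compact support in $Y$, such that $\int g\,dm_\varphi=\ip{g^\natural\varphi}{\varphi}$ for all $g\in\C[\T]$.
\item We have $\ip{\pr_s\varphi}{\varphi}=|Ws|\,m_\varphi(\{s\})$.
\item There is $f\in C_c^\infty(G)$ such that $\ip{z\varphi}{\varphi}=\int_H(zf)(h)\,dh$ for all $z\in\ZZ$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ fix $\varphi$. On $L^2(X)^K$, the element $z$ acts through $ze_K\in C_c^\infty(G)$. It is therefore bounded, with adjoint $z^*$. The spectral theorem gives a compactly supported measure on $Y/W$, and $m_\varphi$ is its invariant lift.

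The mass of $Ws$ is the squared norm of the projection of $\varphi$ onto the corresponding eigenspace of $\ZZ$. A smooth vector in this eigenspace generates a representation of finite length \cite{BD}, which is semisimple because it is unitary. This proves (2).

Write $\varphi(Hy)=\int_Hf_0(y^{-1}h)\,dh$ with $f_0\in C_c^\infty(G)$. The map $f_0\mapsto\varphi$ is equivariant, and unfolding gives (3) with $f=f_0^**f_0$, where $f_0^*(y)=\overline{f_0(y^{-1})}$.
\end{proof}

\subsection{The Plancherel formula}
For $f\in C_c^\infty(G)$ and $z\in\ZZ$, Harish-Chandra's formula \cite[VIII.1]{Wal} reads
\begin{equation}\label{planch}
(zf)(y^{-1})=\sum_{(M',\tau)}\int z(s_\tau\chi')\,\tr\big(I_{\chi'}(y)I_{\chi'}(f)\big)\,\mu(\tau\chi')\,d\chi'.
\end{equation}
The sum is finite. In each term, $M'\supset M$ is a Levi subgroup, $\tau$ is a discrete series representation of $M'$ with cuspidal support $(M,\sigma s_\tau)$, and $I_{\chi'}=\iota_{P'}^G(\tau\chi')$. The integral is over the unitary unramified characters of $M'$, with a suitable Haar measure. On this group $\mu(\tau\chi')$ is continuous. By the product formula \cite[IV.3, V.2]{Wal}, it is a constant multiple of $\prod_\alpha\mu_\alpha(\sigma s_\tau\chi')$, where $\alpha$ runs over the reduced roots of $A_M$ in the unipotent radical of $P'$.

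The next lemma is the easy part of the description of discrete series in \cite{Hei}. Let $\rr_{M'}\subset\am$ be the span of the coroots of $A_M$ in $M'$.

\begin{lem}\label{span}
The space $\rr_{M'}$ is spanned by the $b_\alpha$, for $\alpha$ a root in $M'$, such that $\mu_\alpha$ has a pole at $\sigma s_\tau$.
\end{lem}

\begin{proof}
Put $\rho=\sigma s_\tau$ and embed $\tau$ in some $\iota_P^{M'}\rho$. Suppose that $\mu_\alpha$ has no pole at $\rho$. Then the two representations of $M_\alpha$ induced from $\rho$ are irreducible or essentially unitary \cite[\S1]{Sol}. They are thus semisimple with the same constituents, and so isomorphic. Hence $\iota_P^{M'}\rho$ does not change when the chamber of $P$ crosses the wall of $\alpha$.

If the lemma fails, some nonzero $\xi\in\rr_{M'}$ is killed by all the roots in $M'$ that have a pole. Move a generic point of the chamber of $P$ in the directions $\pm\xi$. This embeds $\tau$ in representations $\iota_{P_\pm}^{M'}\rho$, with $\pm\xi$ in the closed chamber of $P_\pm$. By Casselman's Criterion, the linear form $\log|\omega_\rho|$ is negative at both $\xi$ and $-\xi$, which is absurd.
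\end{proof}

\subsection{Hecke operators and Jacquet modules}\label{sec-jac}
Let $K$ be good. We recall two facts from \cite[\S\S3.3, 4.1]{Cas}. First, $T_{b_1b_2}=T_{b_1}T_{b_2}$ when $b_1$ and $b_2$ lie in one closed Weyl chamber of $A_0$. Second, let $b=\beta(\varpi)$, write $Q_\beta=M_\beta U$, and let $\pi$ be admissible. The map $\pi^K\to\pi_U^{K\cap M_\beta}$ is surjective and carries $T_b$ to $q^{-r_G(\beta)/2}\pi_U(b)$, and $T_b$ is nilpotent on its kernel.

By the Geometric Lemma, $(\iota_P^G\sigma\chi)_U$ has a filtration with at most $|W_0|$ steps, on each of which $b$ acts by a scalar $\omega_{\sigma\chi}(\beta'(\varpi))$. Here $\beta'\in X_*(A_M)$ is conjugate to $\beta$. So on the $K$-fixed vectors of any subquotient of $\iota_P^G\sigma\chi$ we have
\begin{equation}\label{minpoly}
T_b^{\,\dim(\iota_P^G\sigma)^K}\prod_{\beta'}\Big(T_b-q^{-r_G(\beta)/2}\omega_{\sigma\chi}(\beta'(\varpi))\Big)^{|W_0|}=0.
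\end{equation}

\section{Construction of relative discrete series: The main theorem}\label{sec-main}

\begin{thm}\label{main}
Let $X=H\backslash G$ be as in Section \ref{sec-not}.
\begin{enumerate}
\item If an RDS has cuspidal support $(M,\sigma s)$, then $s$ is a vertex of $\A$. The number of RDS in a Bernstein component, up to isomorphism, is bounded in terms of $G$ and $H$.
\item Let $(g,a)$ be adapted to $s\in\T$. For $\varphi\in C_c^\infty(X)$ and $x\in X$,
\[
(\pr_s\varphi)(x)=(E_n\varphi)(x)\qquad\text{for all sufficiently large }n.
\]
\item There is an integer $N\geq1$, depending only on $G$ and $H$, such that the cuspidal support $(M,\rho)$ of any RDS satisfies $\omega_\rho(a)^N\in p^{\Z}$ for all $a\in A_M$.
\item For every irreducible $\pi$, every $\gamma\in\Aut(\C)$ and every $\varphi\in C_c^\infty(X)$,
\begin{equation}\label{equiv}
\gamma\circ(\pr_\pi\varphi)=\pr_{\pi^\gamma}(\gamma\circ\varphi).
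\end{equation}
The multiplicities of $\pi$ and $\pi^\gamma$ in $L^2(X)$, finite or not, are equal. If $\varphi$ is $\Q$-valued, then $\pr_\pi\varphi$ has algebraic values and $\sum_\pi\pr_\pi\varphi$ is $\Q$-valued.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Proposition \ref{atom}, the measures $m_\varphi$ have atoms only at vertices. Lemma \ref{meas}(2) gives the first claim.

Let $\alpha^\sharp$ generate $X_*(A_M)\cap\R\alpha^\vee$. Let $\Sigma_M\subset X_*(A_M)$ consist of the $\alpha^\sharp$ and the conjugates of elements of $\B$. This finite set depends on neither $\sigma$ nor $\varpi$. Each hypersurface of $\A$ prescribes the value of $\chi(\beta(\varpi))$ for some $\beta\in\Sigma_M$, and the size of $\A$ is bounded by \eqref{mu}. A vertex satisfies such equations for a basis of $\am$ contained in $\Sigma_M$. The number of solutions is at most the index in $M/M^1$ of the lattice spanned by this basis. Finally, at most $|W_0|$ irreducible representations have a given cuspidal support. This proves the second claim.

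(2) By Lemma \ref{meas} and Proposition \ref{atom}, we have $\ip{E_n\varphi}{\varphi}=\ip{\pr_s\varphi}{\varphi}$ for large $n$. By polarization, $\ip{E_n\varphi}{\psi}=\ip{\pr_s\varphi}{\psi}$ for each $\psi\in C_c^\infty(X)$ and large $n$. Take $\psi=1_{xK}$, where $K$ fixes $\varphi$.

(3) By (1), there is a basis of $\am$ consisting of elements $\beta\in\Sigma_M$ that come from hypersurfaces through $\rho$. Each satisfies $\omega_\rho(\beta(\varpi))^2\in p^{\Z}$. For an $H$-pair this holds by definition, and for a reducibility pair it is Proposition \ref{red}. Let $N$ be twice a common multiple of the indices in $X_*(A_M)$ of the lattices spanned by bases in $\Sigma_M$, for all $M$. Then $\omega_\rho(\beta(\varpi))^N\in p^{\Z}$ for all $\beta\in X_*(A_M)$. This argument applies to every uniformizer $\varpi$, and the uniformizers generate $F^\times$.

(4) Let $\pi$ be an RDS with cuspidal support $(M,\sigma s)$. By (3), and since $\omega_\sigma$ has finite order, each value of $s$ has a positive power in $p^{\Z}$. Therefore
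\[
\re(\gamma s)=\re s.
\]
Let $\sigma'$ be as in \S\ref{sec-gal}, with arrangement $\A'$. Because the real parts agree, one element $a$ satisfies conditions (2) and (3) of Definition \ref{adapted} both for $(\A,s)$ and for $(\A',\gamma s)$. Choose $g$ with $g(s)=1$ that vanishes to high order at every $\chi\neq s$ such that $\chi$ is a vertex of $\A$ or $\gamma\chi$ is a vertex of $\A'$. Let $g^\gamma$ be obtained by applying $\gamma$ to its coefficients. Then $(g,a)$ is adapted to $s$ and $(g^\gamma,a)$ is adapted to $\gamma s$. By \S\ref{sec-gal}, the sequence attached to the second pair is $E_n^\gamma$. For each $x$ and large $n$, part (2) and \eqref{galz} give
\[
\gamma\big((\pr_s\varphi)(x)\big)=\gamma\big((E_n\varphi)(x)\big)=\big(E_n^\gamma(\gamma\circ\varphi)\big)(x)=\big(\pr_{\gamma s}(\gamma\circ\varphi)\big)(x).
\]
Composition with $\gamma$ carries a $\pi$-isotypic submodule of $C^\infty(X)$ to a $\pi^\gamma$-isotypic one. Comparing isotypic components, we get \eqref{equiv} for $\pi$. In particular $\pi^\gamma$ is an RDS. Applying this to $\gamma^{-1}$ shows that both sides of \eqref{equiv} vanish when $\pi$ is not an RDS.

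The semisimple module $\pr_\pi C_c^\infty(X)$ is dense in the $\pi$-isotypic subspace of $L^2(X)$. If it has finite length, then it is admissible and so contains all smooth vectors of that subspace. Its length is therefore the multiplicity of $\pi$, and by \eqref{equiv} this length is preserved by $\gamma$.

Let $\varphi$ be $\Q$-valued. It has nonzero projection to only finitely many Bernstein components, so by (1) only finitely many $\pr_\pi\varphi$ are nonzero. By \eqref{equiv}, these functions are permuted by $\Aut(\C)$. The last assertion follows.
\end{proof}

For a symmetric space, the Kato--Takano criterion \cite[Theorem 4.7]{KT} concerns the exponents $\chi$ of $\pi$, relative to $\lambda\in\Hom_H(\pi,1)$, along a $\theta$-split parabolic subgroup with Levi factor $M$. It says that $\lambda$ is square integrable if and only if all of them satisfy $|\chi(a)|<1$ for $a\in S_M^-\setminus S_GS_M^1$. Here $S_M$ is the $(\theta,F)$-split component of $M$, with dominant part $S_M^-$ and maximal compact subgroup $S_M^1$.

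\begin{cor}\label{symm}
Let $H=Z_GG^\theta$, let $\pi$ be irreducible, and let $\lambda\in\Hom_H(\pi,1)$ be nonzero and square integrable.
\begin{enumerate}
\item For every $\gamma\in\Aut(\C)$, the form $\lambda^\gamma\in\Hom_H(\pi^\gamma,1)$ is square integrable.
\item The inequalities of Kato--Takano hold in the uniform form $|\chi(a)|\leq p^{-1/N}$.
\end{enumerate}
\end{cor}

\begin{proof}
The space $\Hom_H(\pi,1)$ is finite dimensional \cite{Del10}. As in the proof above, the relative matrix coefficients of $\lambda$ therefore lie in $\pr_\pi C_c^\infty(X)$. Their composites with $\gamma$ are those of $\lambda^\gamma$, so (1) follows from \eqref{equiv}. Every exponent of $\pi$ is a restriction of the central character of a representative of its cuspidal support. Hence $|\chi(a)|^N\in p^{\Z}$, which gives (2).
\end{proof}

For the Langlands exponent, the constant $N$ can be replaced by $2$.

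\begin{cor}
Suppose that the RDS $\pi$ is the Langlands quotient of $\iota_{P'}^G\tau$, where $\tau$ is an essentially tempered representation of $M'$. Then $|\omega_\tau(a)|^2\in p^{\Z}$ for all $a\in A_{M'}$.
\end{cor}

\begin{proof}
Let $\gamma\in\Aut(\C)$ and let $c$ be complex conjugation. Both $\pi$ and $\pi^\gamma$ are unitary, and $\gamma$ commutes with taking contragredients. So the commutator $\kappa=(\gamma c)^{-1}c\gamma$ fixes $\pi$. Since $\kappa$ fixes $q^{1/2}$, it permutes the exponents of $\pi$ along the parabolic subgroup opposite to $P'$. By Theorem \ref{main}(3), it preserves their absolute values. Among these exponents, $\omega_\tau$ is the only one with absolute value $|\omega_\tau|$ \cite[VII.4]{Ren}. Thus $\kappa$ fixes $y=\omega_\tau(a)$, and
\[
\gamma(|y|^2)=|\gamma(y)|^2=|y|^2.
\]
Hence $|y|^2$ is rational. It is also a rational power of $p$.
\end{proof}

\begin{rmk}\label{limits}
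The construction in Theorem \ref{main}(2) is exhaustive: the limits span a dense subspace of the discrete spectrum. At some vertices all the limits are zero, and we have no closed criterion for when this happens. The conjectures of \cite{SV} also predict finer integrality than Theorem \ref{main}(3), namely exponents that are half-integral with respect to $q$. We do not prove this.
\end{rmk}

\section{Reducibility points: Known results and rationality}\label{sec-red}

Lusztig conjectured that the numbers $uv$ and $u/v$ in \eqref{mu} are powers of $q$. This is known for most simple groups \cite{Sol}. We need only a weak form of the conjecture, but we need it for every group, so we include a proof. It rests on the following facts about a semisimple group $G$ over $F$.
\begin{enumerate}
\item[(F1)] Formal degrees of discrete series are rational. This is a result of Meyer; see \cite[Theorem 3.8]{KSV}.
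\item[(F2)] There is a decreasing sequence of cocompact lattices $\Gamma_i$, normal in $\Gamma_0$ and with trivial intersection. Each discrete series representation embeds in $C^\infty(\Gamma_i\backslash G)$ for large $i$ \cite[Theorems 3.10 and 3.11]{KSV}.
\item[(F3)] For $\ell\neq p$, an irreducible $\overline{\Q}_\ell$-representation has an admissible invariant $\overline{\Z}_\ell$-lattice if and only if its cuspidal support has one \cite[Corollary 1.6]{DHKM}.
\end{enumerate}

\begin{prop}\label{red}
Let $\rho$ be an irreducible cuspidal representation of $M$ at which $\mu_\alpha$ has a pole. Let $\alpha^\sharp$ generate $X_*(A_M)\cap\R\alpha^\vee$. Then $\omega_\rho(a)^2\in p^{\Z}$ for all $a\in\alpha^\sharp(F^\times)$.
\end{prop}

\begin{proof}
The intertwining integrals defining $\mu_\alpha$ involve only unipotent subgroups of $M_\alpha$. We may therefore restrict to the derived group of $M_\alpha$ (see \cite[\S2]{Sol}), and assume that $G$ is semisimple and $P=MU$ is maximal. Choose the base point $\sigma$ as in \eqref{mu}, and write $\sigma_y$ for the twist with coordinate $y$. The nontrivial Weyl element fixes $\sigma$ and inverts $A_M$, so $\omega_\sigma$ is quadratic on $A_M$. It suffices to show that $u^2,v^2\in p^{\Z}$.

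In this component, the Plancherel measure has a continuous part $\kappa\mu_0(y)\,dy$ on $|y|=1$, where $\kappa>0$ and $dy$ is the invariant probability measure. By Lemma \ref{span} and Casselman's Criterion, the Jacquet module along $P$ of a discrete series representation is either $\sigma_u$, or $\sigma_{-v}$ with $v<1$. Let $\Delta_u$ and $\Delta_v$ be the sums of the formal degrees of the two kinds. They are rational by (F1). The residue theorem gives $\int\mu_0\,dy=2/(1+uv)$ and, for $j\geq1$,
\begin{equation}\label{res}
\int y^j\mu_0(y)\,dy=-\frac1{(1+uv)(u+v)}\left(\frac{1-u^2}u\,u^j+\frac{1-v^2}v\,(-v)^j\right).
\end{equation}
Let $\Delta=2\kappa/(1+uv)$ be the mass of the continuous part.

We claim that $\Delta$ is rational. Take a good $K$ with $\sigma^{K\cap M}\neq0$, and let $e\in C_c^\infty(G)$ be the projection of $e_K$ to the component. It is an idempotent. For large $i$, no conjugate of a nontrivial element of $\Gamma_i$ meets the support of $e$. The rank of $e$ on $L^2(\Gamma_i\backslash G)$ is then $\vol(\Gamma_i\backslash G)e(1)$, so $e(1)\in\Q$. On the other hand,
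\[
e(1)=\Delta\dim(\iota_P^G\sigma)^K+\sum_\pi\deg(\pi)\dim\pi^K,
\]
where $\pi$ runs over the discrete series in the component. The claim follows from (F1).

Now let $a\in A_M$ strictly contract $U$ and satisfy $\omega_\sigma(a)=1$. Its image in $\Lambda$ is $jb_\alpha$ with $j\geq1$. For large $n$ we have $e(a^{-n})=0$. Expand this value by the Plancherel formula, and compute the traces of $T_a^n$ by \S\ref{sec-jac}. After cancelling a common factor, we find
\[
0=2\kappa\int y^{jn}\mu_0(y)\,dy+\Delta_u\,u^{jn}+\Delta_v\,(-v)^{jn}.
\]
Take $n$ even and compare with \eqref{res}. If $u\neq v$, then
\[
\Delta_u=\Delta\,\frac{1-u^2}{u(u+v)},\qquad\Delta_v=\Delta\,\frac{1-v^2}{v(u+v)},\qquad\text{so}\quad\frac{\Delta+\Delta_u}{\Delta+\Delta_v}=\frac vu.
\]
In all cases, $(\Delta_u+\Delta_v)/\Delta=(uv)^{-1}-1$. Hence $uv$ and $u/v$ are rational, and so are $u^2$ and $v^2$.

Let $y\in\{u,v\}$ with $y<1$. The same formulas show that some discrete series representation $\pi$ has cuspidal support $\sigma_{\pm y}$. Fix $\ell\neq p$ and an isomorphism $\C\cong\overline{\Q}_\ell$. By (F2), $\pi$ is a space of functions on some $\Gamma_i\backslash G$, and the integral-valued functions form an admissible lattice in it. By (F3), $\omega_{\sigma_{\pm y}}(a)=(\pm y)^j$ is an $\ell$-adic unit. Thus the positive rational number $y^2$ is a unit at every $\ell\neq p$, and so is a power of $p$.
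\end{proof}

\section{Computation of moments and atoms of spectral measures}\label{sec-mom}

Fix $(M,\sigma)$ and $\varphi\in C_c^\infty(X)$, and put $m=m_\varphi$.

\begin{defn}
A compactly supported complex measure $\nu$ on $\T$ is \emph{$\A$-finite} if, for every flat $\rr$, the function $a\mapsto\int x_aD_\rr\,d\nu$ on $\Lambda$ vanishes outside finitely many cosets of $\Lambda\cap\rr$.
\end{defn}

This is the support condition of \cite{DPV}, with general constants in the difference operators. We verify it by means of the following observation.

\begin{lem}\label{fub}
Let $\rr'\subset\rr$ be rational subspaces and let $C$ be a coset of $\T^u_{\rr'}$. Let $R=\sum_{a'\in S}R_{a'}x_{a'}$, with $S\subset\Lambda$ finite. Let $Q\in\C[\T]$ be invariant under $\T_\rr$ and not identically zero on $C$. If $R/Q$ is integrable on $C$, then $\int_Cx_aR/Q\,d\chi=0$ unless $a\in-S+(\Lambda\cap\rr)$.
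\end{lem}

\begin{proof}
Integrate first over the orbits of $\T_\rr^u$ in $C$, on which $Q$ is constant.
\end{proof}

\begin{prop}\label{finite}
The measure $m$ is $\A$-finite.
\end{prop}

\begin{proof}
By Lemma \ref{meas}(3), $\ip{z\varphi}{\varphi}$ is given by \eqref{haareq}. Let $\Phi_t(z)$ be the result of inserting the factor $t^{n_1+\dots+n_r}$ in each term. For fixed $z$ this is a polynomial in $t$, and $\Phi_1(g^\natural)=\int g\,dm$. Put $d_{b,c,t}=1-tx_b/c$ for an $H$-pair, and $d_{b,c,t}=d_{b,c}$ for a reducibility pair. Define $D_{\rr,t}$ like $D_\rr$, using these factors.

Suppose that $|t|$ is small, and choose a good $K$ under which all the $f'$ are bi-invariant. Substitute \eqref{planch} and sum the geometric series. They converge uniformly, because $T_b$ has norm at most one in a unitary representation. We find that $\Phi_t(z)$ is a finite sum of terms
\[
\int z(s_\tau\chi')\,\tr\Big(\prod_{j=1}^r\big(1-t\,q^{r_H(\beta_j)}I_{\chi'}(T_{b_j})\big)^{-1}\,I_{\chi'}(f')\Big)\,\mu(\tau\chi')\,d\chi'.
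\]
In the compact picture, $I_{\chi'}(T_b)$ and $I_{\chi'}(f')$ are matrices of regular functions of $\chi'$. By \eqref{minpoly} and Definition \ref{arr}(2), the trace becomes a polynomial in $(\chi',t)$ after multiplication by the product of the $d_{b,c,t}(s_\tau\chi')^k$ over all $H$-pairs. By the product formula, $\mu(\tau\chi')$ becomes a polynomial after multiplication by the $d_{b,c}(s_\tau\chi')$ for the reducibility pairs with $b\notin\rr_{M'}$. Let $Q_t$ be the product of all these factors.

The map $\chi'\mapsto s_\tau\chi'$ is a finite covering of $C=s_\tau\T^u_{\rr_{M'}}$. Summing over its fibres, we write the term as
\[
\Psi_t(z)=\int_Cz\,R_t/Q_t\,d\chi,\qquad R_t\in\C[\T][t],
\]
where $R_t/Q_t$ is bounded on $C$. This formula defines $\Psi_t$ on all of $\C[\T]$.

Let $\rr$ be a flat. If $\rr_{M'}\not\subset\rr$, then by Lemma \ref{span} some reducibility factor of $D_{\rr,t}$ vanishes on $C$, so $\Psi_t(x_aD_{\rr,t})=0$ for all $a$. If $\rr_{M'}\subset\rr$, then $D_{\rr,t}$ cancels every factor of $Q_t$ with $b\notin\rr$. The remaining denominator is invariant under $\T_\rr$. By Lemma \ref{fub}, $\Psi_t(x_aD_{\rr,t})=0$ outside a finite set of cosets of $\Lambda\cap\rr$ that does not depend on $t$.

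For $w\in W$, the function $(x_aD_{\rr,t})\circ w$ is a constant multiple of $x_{w^{-1}a}D_{w^{-1}\rr,t}$. It follows that
\[
\Phi_t\big((x_aD_{\rr,t})^\natural\big)=0
\]
for all small $t$ and all $a$ outside a fixed finite set of cosets of $\Lambda\cap\rr$. The left side is a polynomial in $t$, so it also vanishes at $t=1$.
\end{proof}

The next step uses positivity. We first note that
\begin{equation}\label{dense}
\C[\T]\text{ is dense in }C(Y_0)\text{ for every compact $W$-stable }Y_0\subset Y.
\end{equation}
Indeed, $\ZZ$ is closed under complex conjugation on $Y_0$ and separates orbits, so it is dense in $C(Y_0/W)$. A continuous function can be interpolated by a polynomial on each orbit, and these polynomials can be patched with a partition of unity on $Y_0/W$.

For a layer $L$, let $m_L$ be the restriction of $m$ to $L^\circ$. Thus $m=\sum_Lm_L$.

\begin{prop}\label{struct}
For each layer $L$ there is $R_L\in\C[\T]$ such that $m_L$ is the measure $(R_L/D_{\rr_L})\,d\chi$ on $L^{\tp}$.
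\end{prop}

\begin{proof}
We use descending induction on $\dim L$. Put $\rr=\rr_L$ and $D=D_\rr$. If $\dim L'>\dim L$, then $m_{L'}$ has the stated form, and this implies that it is $\A$-finite. Indeed, for a flat not containing $\rr_{L'}$ the relevant polynomial vanishes on $L'$ by \eqref{Dzero}, and for the other flats Lemma \ref{fub} applies. By Proposition \ref{finite}, the measure $m'=m-\sum_{\dim L'>\dim L}m_{L'}$ is $\A$-finite.

By \eqref{Dzero}, $Dm'$ is the sum of the $Dm_{L'}$ over the layers with $\rr_{L'}=\rr$. These layers are distinct cosets of $\T_\rr$. Multiply by a polynomial equal to one on $L$ and to zero on the others. We conclude that the moments $\int x_a\,d\nu$ of $\nu=Dm_L$ vanish outside finitely many cosets of $\Lambda\cap\rr$. Since $\nu$ is carried by $L$, there is $R\in\C[\T]$ with
\begin{equation}\label{mom}
\int g\,d\nu=\int_{L^{\tp}}gR\,d\chi\qquad\text{for all }g\in\C[\T].
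\end{equation}
As $D$ has no zero on $L^\circ$, it suffices to prove that $\nu=R\,d\chi$. This follows from \eqref{dense} if $R|_L=0$ or if $L^{\tp}\subset Y$. We assume that $R|_L\neq0$ and prove that $L^{\tp}\subset Y$.

By \eqref{mom}, a polynomial that vanishes on the support of $\nu$ vanishes on $L$. Hence $L\cap Y$ is Zariski dense in $L$. It is contained in the union of the cosets $wL^*$, for $w\in W$, so $L=wL^*$ for some $w$. Consequently $L^{\tp}=w(L^{\tp})^*$.

Let $W_L$ be the stabilizer of $L$ in $W$. Choose a polynomial $h_0$ that vanishes on the other $W$-translates of $L$ but not on $L$, and put $h=\prod_{w\in W_L}(Dh_0)\circ w$. For $g\in\C[\T]^{W_L}$, define
\[
z=\sum_{w\in W_L\backslash W}(gh)\circ w\in\ZZ.
\]
Then $z=gh$ on $L$, and $z^*=\bar z$ on $Y$. Write $\|\cdot\|$ for the supremum norm on $L^{\tp}$. By the previous paragraph, $\|z^*\|=\|z\|=\|gh\|$. So \eqref{mom} gives
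\[
\int|g|^2|h|^2\,dm_L=\int g\,\frac hD\,z^*\,d\nu=\int_{L^{\tp}}g\,\frac hD\,z^*R\,d\chi\leq C_0\|g\|^2,
\]
with $C_0$ independent of $g$. Apply this to the powers of $g$. It follows that $|g(\chi)|\leq\|g\|$ for every $\chi$ in the support of $|h|^2m_L$.

Fix such a $\chi$ and let $a\in\Lambda$. The functions $x_a\circ w$, for $w\in W_L$, all have absolute value $e^{\ip{c_L}{a}}$ on $L^{\tp}$. Take for $g$ their elementary symmetric functions. This bounds the coefficients of a monic polynomial with root $\chi(a)$, and gives $|\chi(a)|\leq C_1e^{\ip{c_L}{a}}$ with $C_1$ depending only on $|W_L|$. Since $a$ is arbitrary, $\re\chi=c_L$.

Thus $hm_L=(h/D)\nu$ is carried by $L^{\tp}$. By \eqref{mom}, it has the same Fourier coefficients as $(h/D)R\,d\chi$, so the two measures are equal. The density $(h/D)R$ is a nonzero regular function on $L$. Therefore the support of $m$ contains all of $L^{\tp}$, and $L^{\tp}\subset Y$.
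\end{proof}

\begin{prop}\label{atom}
The atoms of $m$ are vertices. If $(g,a)$ is adapted to $s\in\T$, then
\[
\int g(\chi)\left(\frac{\chi(a)}{s(a)}\right)^ndm(\chi)=m(\{s\})\qquad\text{for all sufficiently large }n.
\]
\end{prop}

\begin{proof}
The first statement follows from Proposition \ref{struct}. Put $y=x_a/s(a)$ and $I_n=\int gy^n\,dm$. Since $a$ lies in no flat other than $\am$, Proposition \ref{finite} shows that
\begin{equation}\label{kill}
\text{for each }g'\in J,\qquad\int g'y^n\,dm=0\quad\text{for large }n.
\end{equation}
The polynomial $(y-1)^{d_J}g$ vanishes to order at least $d_J$ at every vertex, so it lies in $J$. By \eqref{kill}, the difference of order $d_J$ of the sequence $I_n$ is eventually zero. Hence $I_n$ is eventually a polynomial in $n$, and it is enough to show that $I_n\to m(\{s\})$.

Choose $e\in\C[\T]$ that vanishes on every layer not containing $s$, and such that $e-1$ vanishes to order greater than $d_J$ at $s$. Then $ge-g\in J$. By \eqref{kill}, for large $n$,
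\[
I_n=\sum_{L\ni s}\int ge\,y^n\,dm_L.
\]
By Proposition \ref{struct}, each $m_L$ has an integrable density on $L^{\tp}$. If $c_L\neq\re s$, then $|y|=\exp\ip{c_L-\re s}{a}<1$ on $L^{\tp}$, and the term tends to zero. If $c_L=\re s$ and $\dim L>0$, then $L^{\tp}=s\T^u_{\rr_L}$. As $a\notin\rr_L$, the function $y$ is given there by a nontrivial character of $\T^u_{\rr_L}$, and the term tends to zero by the Riemann--Lebesgue lemma. The only other possible layer is $L=\{s\}$, which occurs when $s$ is a vertex and contributes $m(\{s\})$.
\end{proof}

\end{document}
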